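\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\loc}{\mathrm{loc}}

\title[White noise and derivative NLS]{Almost sure well-posedness and invariance of white noise for Schr\"odinger equations with a derivative nonlinearity below the scaling critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

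\begin{document}
\begin{abstract}
We study the equation $(i\p_t+\p_x^2)u=\p_x(\overline{u}^2)$ on the real line with white noise initial data. These data do not decay, and they fail to belong to the scaling critical space $H^{-1/2}$ even locally. We prove that the frequency truncated solutions converge globally in time without renormalization, that the limit preserves white noise, and that it is the only weak solution with this property. The same method constructs the Gibbs dynamics of Schr\"odinger maps from $\R$ to $\Sp$, identifies it with the low temperature limit of the classical Heisenberg chain, and shows that it is mixing modulo rotations. The proofs rest on B\"acklund transformations which preserve Brownian motion.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the initial value problem
\begin{equation}\label{DNLS}
\begin{cases}
(i\p_t+\p_x^2)u=\p_x(\overline{u}^2),\quad (t,x)\in\R\times\R,\\
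u(0,x)=u_0(x),\quad x\in\R.
\end{cases}
\end{equation}
It is the case $d=1$, $m=2$ of the family
\begin{equation}\label{family}
(i\p_t+\Delta)u=\p_1(\overline{u}^m),\quad x\in\R^d,
\end{equation}
whose critical Sobolev exponent is $s_c=d/2-1/(m-1)$. Thus $s_c=-1/2$ for \eqref{DNLS}. If $u=\p_xU$, the equation reads
\begin{equation}\label{Ueq}
(i\p_t+\p_x^2)U=(\p_x\overline{U})^2.
\end{equation}
Our goal is to solve \eqref{DNLS} for all time when $u_0$ is white noise, which belongs to $H^s_{\loc}$ only for $s<s_c$. In parallel we treat the Schr\"odinger map equation
\begin{equation}\label{SM}
\p_tS=S\times\p_x^2S,\quad S:\R\times\R\to\Sp.
\end{equation}
In a stereographic coordinate it becomes $(i\p_t+\p_x^2)Z=2\overline{Z}(\p_xZ)^2/(1+|Z|^2)$, which has the same scaling as \eqref{Ueq}.

We begin with earlier work on related problems. Bourgain (\cite{Bo94}, \cite{Bo00}) constructed Gibbs dynamics for one dimensional nonlinear Schr\"odinger equations, on the circle and in infinite volume. White noise is one derivative rougher than those Gibbs measures. Its invariance under KdV was proved by Quastel and Valk\'o (\cite{QV}) on the circle, and by Killip, Murphy and Vi\c{s}an (\cite{KMV}) on the line. Oh, Tzvetkov and Wang (\cite{OTW}) treated the renormalized fourth order cubic Schr\"odinger equation on the circle. In all these results the data are subcritical for the scaling.

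For the cubic Schr\"odinger equation of second order, Harrop-Griffiths, Killip and Vi\c{s}an (\cite{HKV}) proved well-posedness in $H^s(\R)$ in the sharp range $s>-1/2$. The problem of white noise for that equation is discussed in \cite{OQV}. It is critical for the probabilistic scaling of Deng, Nahmod and Yue (\cite{DNY}), whose theory covers the subcritical range. The Hasimoto transform relates it to the Gibbs dynamics of \eqref{SM}. Angelopoulos, Killip and Vi\c{s}an (\cite{AKV}) pursued this relation for integrable lattice models. For finite energy data, Sulem, Sulem and Bardos (\cite{SSB}) obtained solutions of \eqref{SM} as limits of spin chains.

We turn to \eqref{family}. Gr\"unrock (\cite{Gr}) proved local well-posedness for $s>s_c$ when $m+d\geq4$, and global well-posedness of \eqref{DNLS} in $L^2$. Hirayama (\cite{Hi1}, \cite{Hi2}) proved small data global well-posedness and scattering at $s=s_c$ for every pair $(d,m)$ other than $(1,2)$. This last pair behaves like the cubic equation, since a normal form produces a resonant cubic term (see \cite{HN}). On the other hand, it is a form of the integrable modified Boussinesq system (\cite{FG}). We use this structure to pass below $s_c$.

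To state the results, fix $\sigma>0$ and let $U_0=\sigma(B_1+iB_2)$, where $B_1,B_2$ are independent two-sided standard Brownian motions. Then $u_0=\p_xU_0$ is complex white noise. Put $\omega=e^{2\pi i/3}$ and define real functions $a_j,b_j$ by $b_j+ia_j=2\omega^jU$. Since $\omega^jU$ solves \eqref{Ueq} whenever $U$ does, taking real parts shows that, for smooth $U$, \eqref{Ueq} is equivalent to
\begin{equation}\label{cons}
\p_te^{b_j}+\p_x(e^{b_j}\p_xa_j)=0,\quad j=1,2,3.
\end{equation}
For Brownian $U$ the increments of $a_j$ and $b_j$ are independent. So the product $e^{b_j}\p_xa_j$ is defined without ambiguity by a Wiener integral. Likewise, for a Brownian motion $S$ on $\Sp$, the It\^o and Stratonovich meanings of $S\times\p_xS$ agree.

\begin{defn}\label{defsol}
A \emph{Brownian solution} of \eqref{Ueq} is a random continuous function $U$ on $\R^2$ such that $U(t,\cdot)-U(t,0)$ has the law of $U_0$ for each $t$, and \eqref{cons} holds in distributions almost surely.

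A \emph{Brownian solution} of \eqref{SM} is a random continuous map $S:\R^2\to\Sp$ such that $S(t,\cdot)$ is a stationary Brownian motion with generator $\frac12\Delta_{\Sp}$ for each $t$, and $\p_tS=\p_x(S\times\p_xS)$ holds in distributions almost surely.
\end{defn}

Let $\varphi\in C_0^\infty(\R)$ be real and even with $\varphi(0)=1$, and let $P_\ep$ be the Fourier multiplier $\varphi(\ep\xi)$. Let $u_0^L$ be the $L$-periodic extension of the restriction of $u_0$ to $[-L/2,L/2]$. We denote by $u_{\ep,L}$ the smooth periodic solution of
\begin{equation}\label{trunc}
(i\p_t+\p_x^2)u=P_\ep^2\p_x(\overline{u}^2),\quad u(0)=P_\ep u_0^L.
\end{equation}

\begin{thm}\label{thmA}
Let $\sigma>0$ and $s<-1/2$.\\
{\rm (i)} There is a Brownian solution $U$ of \eqref{Ueq} with $U(0)=U_0$. Two Brownian solutions on the same probability space with the same initial value coincide almost surely.\\
{\rm (ii)} Put $u=\p_xU$. Then $u\in C(\R;H^s_{\loc})$ almost surely and $u(t)=\Phi_t(u_0)$. The measurable maps $\Phi_t$ preserve white noise and satisfy $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere.\\
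{\rm (iii)} As $\ep\to0$ and $L\to\infty$ at arbitrary rates, $u_{\ep,L}\to u$ in probability in $C(\R;H^s_{\loc})$.
\end{thm}

The classical Heisenberg chain with free ends is the system
\begin{equation}\label{chain}
\dot S_n=\ep^{-2}S_n\times(S_{n+1}+S_{n-1}),\quad S_n\in\Sp,\quad |n|\leq K,
\end{equation}
where $S_{\pm(K+1)}=0$. Its Gibbs measure has density proportional to $\exp(\ep^{-1}\sum_nS_n\cdot S_{n+1})$.

\begin{thm}\label{thmB}
Let $\mu$ be the law of stationary Brownian motion on $\Sp$.\\
{\rm (i)} For initial data with law $\mu$, the equation \eqref{SM} has a Brownian solution, unique in the sense of Theorem~\ref{thmA}. It has the form $S(t)=\Phi_t(S(0))$, where the maps $\Phi_t$ preserve $\mu$ and satisfy the group law almost everywhere.\\
{\rm (ii)} Start \eqref{chain} from its Gibbs measure, place $S_n$ at $x=\ep n$, and interpolate linearly. As $\ep\to0$ and $\ep K\to\infty$, these fields converge in law in $C(\R^2;\R^3)$ to the Brownian solution.
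\end{thm}

Solutions without spatial decay cannot scatter. For \eqref{SM} we obtain the following substitute.

\begin{cor}\label{mix}
Let $\Phi_t$ be as in Theorem~\ref{thmB}. If $f,g\in L^2(\mu)$ are invariant under rotations of $\Sp$, then
\[
\int(f\circ\Phi_t)\,g\,d\mu\to\int f\,d\mu\int g\,d\mu\quad\text{as }t\to\pm\infty.
\]
\end{cor}

\begin{rem}
To our knowledge, Theorem~\ref{thmA} is the first construction of white noise dynamics for a nonlinear Schr\"odinger equation of second order. Uniqueness is asserted only in the class of Definition~\ref{defsol}, and we do not prove mixing for \eqref{DNLS}. Formally, the flow in Corollary~\ref{mix} is the focusing cubic Schr\"odinger flow on white noise modulo a constant phase. We do not construct that phase.
\end{rem}

Our main tool is a family of B\"acklund transformations $\cA_k$ with three properties. The map $\cA_k$ preserves Brownian motion, it approximates one time step of length $\tau\sim k^{-2}$, and it sends Brownian solutions to Brownian solutions. These properties force every Brownian solution to equal $\lim_{k\to\infty}\cA_k^{\lfloor t/\tau\rfloor}S(0)$ for $t>0$.

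This is a discrete version of the method of commuting flows of Killip and Vi\c{s}an (\cite{KV}, \cite{KMV}). The transformations themselves are classical. For \eqref{SM} see \cite{Ho}, where they serve as a time discretization. The first property is a Burke type theorem in the spirit of \cite{OY} and \cite{CS}. The plan of combining tightness with uniqueness of stationary weak solutions, through exponential variables, follows the theory of energy solutions of the KPZ equation (\cite{GP}).

\medskip
\noindent{\bf Notation.}
Indices $j$ are taken modulo $3$. We put $(\Lambda v)_j=v_{j+1}$ and $H=\{v\in\R^3\,|\,v_1+v_2+v_3=0\}$. Products, quotients, exponentials and logarithms of vectors are taken componentwise. We write $\|X\|_r=(\E|X|^r)^{1/r}$, where $2\leq r<\infty$ is arbitrary and implicit constants may depend on $r$. A prime denotes $\p_x$. Stochastic integrals are taken in the variable $x$, and $\circ\,d$ is the Stratonovich differential. Spaces of continuous functions carry the topology of locally uniform convergence.

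Section 2 puts the two equations in a common form. Section 3 establishes the three properties of $\cA_k$. Section 4 contains the multilinear estimates for \eqref{trunc}. The main results are proved in Section 5.

\section{Brownian solutions and their properties}
By the scaling $U\mapsto U(\lambda^2t,\lambda x)$ we may take $\sigma=1/2$. We distinguish two cases:
\begin{align*}
&\text{Case A:}&&\Sigma=\{S\in(0,\infty)^3\,|\,S_1S_2S_3=1\},&&S^*=1/S,&&\nu=3,&&\ell=\log;\\
&\text{Case B:}&&\Sigma=\Sp,&&S^*=S,&&\nu=1,&&\ell=\mathrm{id}.
\end{align*}
In Case A we write $b=\log S\in H$. The map $U\mapsto b$ is a real linear isomorphism from $\C$ to $H$, and $b_{j+1}-b_{j+2}=-\sqrt3\,a_j$. Hence, for $S(t)=\exp b(\sqrt3\,t)$, the system \eqref{cons} becomes
\begin{equation}\label{common}
\p_tS=\p_x(S^*\times\p_xS^*).
\end{equation}
In Case B this is \eqref{SM}.

We call a random path $S\in C(\R;\Sigma)$ \emph{Brownian} if it is distributed as the time slices in Definition~\ref{defsol}. In Case A this means that $b-b(0)$ is a Brownian motion in $H$ with generator $\frac34\Delta$, and nothing is assumed about $b(0)$. For a Brownian path we put
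\[
I(x)=\int_0^xS^*\times dS^*.
\]
It is the limit of the sums $\sum_iS^*(x_i)\times S^*(x_{i+1})$. So it is a measurable function of the path, and the It\^o and Stratonovich integrals agree. The drift of $S^*$ is parallel to $S^*$, so $I$ has no drift. In Case A we have $dI_j=S_j\,d(b_{j+1}-b_{j+2})$. Since $S\cdot S^*=\nu$ and $S\cdot\circ\,dS^*=0$,
\begin{equation}\label{cross}
S\times\circ\,dI=-\nu\,dS^*.
\end{equation}

In Case A all our constructions commute with multiplication of $S$ by a constant element of $\Sigma$. In estimates at a fixed time we therefore normalize $S=(1,1,1)$ at the left end of the bounded interval under consideration. Then $S$ is adapted, and $S$, $1/S$ and $I$ have moments of all orders. For a Brownian solution the normalizing factor is almost surely locally bounded in $t$. In particular $\sup_{|x|\leq R}|I(t,x)|\in L^2_{\loc}(dt)$ almost surely.

The weak form of \eqref{common} is
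\begin{equation}\label{weak}
\int\chi S(t_2)\,dx-\int\chi S(t_1)\,dx=-\int_{t_1}^{t_2}\Big(\int\chi'\,dI(t)\Big)dt,\quad\chi\in C_0^\infty(\R).
\end{equation}
For $\chi\geq0$ with $\int\chi=1$ we define
\[
F_\chi(S)=\ell\Big(\int\chi S\,dx\Big),\qquad
G_\chi(S)=-D\ell\Big(\int\chi S\,dx\Big)\int\chi'\,dI.
\]
In Case A, $G_\chi$ depends only on the increments of $b$.

\begin{lemm}\label{reg}
Let $(S(t))_{t\in\R}$ be a jointly measurable family of Brownian paths. Assume that, for each $\chi,t_1,t_2$, almost surely the time integral in \eqref{weak} converges absolutely and \eqref{weak} holds. Then
\begin{equation}\label{FG}
F_\chi(S(t_2))-F_\chi(S(t_1))=\int_{t_1}^{t_2}G_\chi(S(t))\,dt.
\end{equation}
Moreover, for $|t-t'|,|x-y|\leq1$,
\begin{equation}\label{holder}
\|\ell(S(t,x))-\ell(S(t',y))\|_r\lesssim|t-t'|^{1/4}+|x-y|^{1/2},
\end{equation}
with a constant depending only on $r$. In particular, $S$ has a modification which is a Brownian solution.
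\end{lemm}
\begin{proof}
In Case B, \eqref{FG} is \eqref{weak}. In Case A, $\int\chi S\,dx$ solves the linear equation $\dot y=G_\chi y$, whose coefficient is locally integrable. This gives \eqref{FG}.

Let $\chi$ be a bump of width $\lambda\leq1$ centered at $x$. The Burkholder inequality gives $\|G_\chi\|_r\lesssim\|\chi'\|_{L^2}\lesssim\lambda^{-3/2}$. Also $\|F_\chi(S)-\ell(S(x))\|_r\lesssim\lambda^{1/2}$. The choice $\lambda=|t-t'|^{1/2}$ yields \eqref{holder}, and Kolmogorov's criterion gives the last claim.
\end{proof}

Let $\eta\geq0$ be a smooth function supported in $(-1,1)$ with integral one. Put $\eta_\delta=\delta^{-1}\eta(\cdot/\delta)$.

\begin{lemm}\label{WZ}
Let $S$ be a Brownian solution. Put $S^\delta=\eta_\delta*S$ and $Y^\delta=\p_x(\eta_\delta*I)$, with convolution in $x$. Then $\p_tS^\delta=\p_xY^\delta$, and
\[
\int_0^xS^\delta\times Y^\delta\,dy\to-\nu\big(S^*(t,x)-S^*(t,0)\big)
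\]
in probability in $L^1_{\loc}(\R^2)$ as $\delta\to0$.
\end{lemm}
\begin{proof}
The first claim follows from \eqref{weak}. For the second it suffices to prove convergence in mean at a fixed time, locally uniformly in $x$. This is the usual Wong--Zakai argument. With $\overline\eta(y)=\int_{-1}^y\eta$ we have
\[
S^\delta(y)=S(y-\delta)+\int_{y-\delta}^{y+\delta}\overline\eta\Big(\frac{y-z}{\delta}\Big)dS(z),\qquad
Y^\delta(y)=\int\eta_\delta(y-z)\,dI(z).
\]
By the stochastic Fubini theorem, the term $S(y-\delta)$ contributes the It\^o integral $\int S\times dI$ in the limit.

The remaining product is bounded in mean square. Since $\int\overline\eta\eta=1/2$, its conditional mean given the past of $y-\delta$ equals half the density of the covariation $dS\times dI$, up to $O(\delta^{1/2})$. After subtracting this mean, the values at points more than $2\delta$ apart are orthogonal. Hence the limit is $\int S\times\circ\,dI$, and \eqref{cross} applies.
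\end{proof}

\section{B\"acklund transformations}
For $p\in\Sigma$ and $X\in\R^3$ we define
\begin{align*}
&\text{Case A:}&&(R_pX)_j=X_{j+1}p_j/p_{j+1},&&W_X(p)_j=3p_j(p_jX_j-p_{j+2}X_{j+2});\\
&\text{Case B:}&&R_pX=(X\cdot p)p+p\times X,&&W_X(p)=-2\big(X-(X\cdot p)p\big).
\end{align*}
In both cases put $V_X(p)=X-R_pX$. The linear map $R_p$ preserves $\Sigma$ and fixes $p$, and the vector fields $V_X,W_X$ are tangent to $\Sigma$. For $k\geq1$ and a continuous path $S$ we consider
\begin{equation}\label{ric}
p'=kV_S(p),\qquad\wt S:=R_pS=S-k^{-1}p'.
\end{equation}

In Case A, \eqref{ric} is the equation for $p_j=\phi_j/\phi_{j+1}$, where
\begin{equation}\label{lin}
\phi_j'=kS_j\phi_{j+1}.
\end{equation}
Positive solutions of \eqref{lin} stay positive, so \eqref{ric} is solvable for all larger $x$. With $\beta=\log p$ and $v=b-\beta$ we have
\begin{equation}\label{logs}
\beta'=k(1-\Lambda)e^v,\qquad\wt b:=\log\wt S=\Lambda v+\beta.
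\end{equation}

In Case B we write $c=S\cdot p$. Inserting $V=V_S(p)=S-cp-p\times S$ gives
\begin{equation}\label{DR}
D_p(R_pS)V=(S\cdot V)p+cV+V\times S=2(p-c\wt S).
\end{equation}

\begin{lemm}\label{alg}
Write $[V,W]=(DV)W-(DW)V$. For $X,Y\in\R^3$ and $S\in\Sigma$,
\begin{equation}\label{br}
[V_X,V_Y]=-\nu^{-1}W_{X\times Y},\qquad[V_S,W_{S^*}]=0.
\end{equation}
If $S$ is Brownian and $p$ is an adapted solution of \eqref{ric}, then
\begin{equation}\label{newflux}
\wt S^*\times d\wt S^*=R_p\,dI-kW_{S^*}(p)\,dx.
\end{equation}
\end{lemm}
\begin{proof}
In Case A, $V_X$ is induced by the matrix $\mathrm{diag}(X)\Lambda$ acting on $\phi$, and $-\frac13W_X$ is induced by $\dot\phi_j=X_{j+2}\phi_{j+2}$. The bracket corresponds to the matrix commutator, and $-\frac13W_{S^*}$ corresponds to $(\mathrm{diag}(S)\Lambda)^2$. This proves \eqref{br}. By \eqref{logs},
\[
\wt b_{j+1}-\wt b_{j+2}=b_{j+2}-b_j-3\beta_{j+2},\qquad
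3\wt S_j\beta_{j+2}'=3kp_j(e^{-v_j}-e^{-v_{j+2}}).
\]
These identities give \eqref{newflux}.

In Case B, $V_X=V^1_X+V^2_X$ with $V^1_X=X-(X\cdot p)p$ and $V^2_X=X\times p$. We have
\[
[V^2_X,V^2_Y]=-[V^1_X,V^1_Y]=V^2_{X\times Y},\qquad[V^2_X,V^1_Y]=V^1_{X\times Y},
\]
which proves \eqref{br}. By \eqref{DR}, $d\wt S=R_p\,dS+2k(p-c\wt S)\,dx$. Since $R_p$ is a rotation and $\wt S\times p=S-cp$, we get \eqref{newflux}.
\end{proof}

For $z\leq x$ and $q\in\Sigma$, let $p(x,z,q)$ be the solution of \eqref{ric} which equals $q$ at $x=z$.

\begin{lemm}\label{sync}
Let $S$ be Brownian. As $z\to-\infty$, $p(\cdot,z,q)$ converges locally uniformly in probability to a solution $p$ of \eqref{ric}. This limit is adapted and does not depend on $q$.

In Case A the convergence is uniform in $q$. Moreover, for $z\leq x-1$, the point $p(x,z,q)$ lies in a compact set which depends only on $k$ and on a bound for $|b|$ on $[x-1,x]$.
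\end{lemm}
\begin{proof}
In Case A the transfer matrix of \eqref{lin} over a unit interval has positive entries, which gives the last claim. By Birkhoff's theorem (\cite{Bi}), such a matrix maps the positive cone to a set of finite diameter $D$ in the Hilbert metric $\max_j|\beta_j-\widehat\beta_j|$, and contracts this metric by the factor $\tanh(D/4)<1$. The number $D$ is invariant under diagonal conjugation, so it depends only on the increments of $b$ in the interval. The factors for consecutive unit intervals are therefore independent and identically distributed, and their product tends to zero.

In Case B the map $q\mapsto p(x,z,q)$ is conformal with factor $J=\exp(-k\int_z^xc\,dy)$. It\^o's formula gives
\[
dc=-c\,dx+k(1-c^2)\,dx+dM,\qquad d\langle M\rangle=(1-c^2)\,dx,
\]
with a martingale $M$ vanishing at $z$. Hence
\[
J\leq e^{2k}e^{-kM-k^2\langle M\rangle}
=e^{2k}\big(e^{-\frac32kM-\frac98k^2\langle M\rangle}\big)^{2/3}\big(e^{-\frac34k^2\langle M\rangle}\big)^{1/3}.
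\]
The first bracket has mean one. Since $p$ is $C^1$, the increment of $\langle M\rangle$ over a unit interval is positive almost surely. By compactness of $\Sp\times\Sp$ and the Markov property, the mean of the second bracket decays exponentially in $x-z$.

By H\"older's inequality $\E J$ decays exponentially as well, uniformly in $S(z)$ and $q$. For $\widehat z<z$ we integrate $J$ along a geodesic from $q$ to $p(z,\widehat z,\widehat q)$. This shows that $p(x,z,q)$ is Cauchy in mean, with a limit independent of $q$. Gronwall's inequality makes the convergence locally uniform in $x$.
\end{proof}

From now on $p=p(x)$ denotes this limit, and we put $\cB_kS=R_pS$.

\begin{prop}\label{burke}
If $S$ is Brownian, so is $\cB_kS$. In Case A, $\|v(x)\|_r\lesssim k^{-1/2}$ and $\|e^{|v(x)|}\|_r\lesssim1$. In Case B, $\|S(x)-p(x)\|_r\lesssim k^{-1/2}$.
\end{prop}
\begin{proof}
In Case A, $v$ is the diffusion $dv=db-k(1-\Lambda)e^vdx$ on $H$. The symmetric part of $1-\Lambda$ on $H$ is $3/2$. Hence, with respect to the density $\exp(-2k\sum_je^{v_j})$, the formal adjoint of the generator is obtained by replacing $\Lambda$ with $\Lambda^{-1}$. Neither diffusion explodes, since both come from positive linear systems. Killing them outside a large ball and letting the radius tend to infinity, we see that they are dual and that the density is invariant.

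By Lemma~\ref{sync}, our $v$ is the stationary process with this density. The moment bounds follow from $\sum_je^{v_j}-3\gtrsim|v|^2$ on $H$. The reversed process $\widehat v(x)=v(-x)$ satisfies
\[
d\widehat v=d\widehat b-k(1-\Lambda^{-1})e^{\widehat v}dx
\]
with a Brownian motion $\widehat b$. By \eqref{logs},
\[
d\big(\wt b(-x)\big)=\Lambda\,d\widehat v-k(1-\Lambda)e^{\widehat v}dx=\Lambda\,d\widehat b.
\]
Since $\Lambda$ is orthogonal, $\wt S$ is Brownian.

In Case B the pair $(S,p)$ has generator $\frac12\Delta_S+kV_S(p)\cdot\nabla_p$. The density $e^{2kc}$ is invariant, because
\[
\tfrac12\Delta_Se^{2kc}=\big(2k^2(1-c^2)-2kc\big)e^{2kc}=k\,\mathrm{div}_p(e^{2kc}V_S).
\]
By the contraction estimate in Lemma~\ref{sync}, our pair is the stationary process with this density. As $2c=2-|S-p|^2$, the moment bound follows. The reversed process has generator
\[
\tfrac12\Delta_S+2k(p-cS)\cdot\nabla_S-kV_S(p)\cdot\nabla_p.
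\]
Apply it to $f(R_pS)$. The first order terms cancel by \eqref{DR}, and $\frac12(\Delta f)(R_pS)$ remains. Thus $\wt S$ is a stationary Brownian motion.
\end{proof}

\begin{prop}\label{consist}
There is a constant $\gamma$ with the following property. Put
\[
\cA_kS=(\cB_kS)(\cdot+k^{-1}-\gamma k^{-2}),\qquad\tau=(2\nu k^2)^{-1}.
\]
Then, for Brownian $S$ and each $\chi$,
\[
\E|F_\chi(\cA_kS)-F_\chi(S)-\tau G_\chi(S)|=o(\tau)\quad\text{as }k\to\infty.
\]
\end{prop}
\begin{proof}
In this proof $o(1)$ refers to every norm $\|\cdot\|_r$. Put $Z=k(S-p)-\frac12p'$. We use $\wt S=S-k^{-1}p'$, integrate by parts and expand the translate of $\chi$. This gives
\[
k^2\int\chi(\cA_kS-S)\,dx=-\int\chi'Z\,dx+\gamma\int\chi'S\,dx+\frac12\int\chi''(S-p)\,dx+o(1).
\]
The third term is $o(1)$ by Proposition~\ref{burke}. We claim that, for a suitable $\gamma$,
\begin{equation}\label{claim}
\int\chi'Z\,dx=\frac1{2\nu}\int\chi'\,dI+\gamma\int\chi'S\,dx+o(1).
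\end{equation}
This proves the proposition. In Case A one passes to logarithms by the inequality $|\log(y_1/y_0)-(y_1-y_0)/y_0|\leq(y_1-y_0)^2/(y_0y_1)$.

In Case B,
\[
p'+S\times p'=k(1+c)(S-p)+k(1-c)S\times p.
\]
Thus $Z=\frac12S\times p'+O(k|S-p|^3)$. Moreover,
\[
\int\chi'S\times p'\,dx=\int\chi'p\times dS-\int\chi''S\times p\,dx=\int\chi'\,dI+o(1).
\]
So \eqref{claim} holds with $\gamma=0$.

In Case A we have $S_j-p_j=S_j(1-e^{-v_j})$ and $p_j'=kS_j(1-e^{v_{j+1}-v_j})$. Also $(\beta_{j+1}-\beta_{j+2})'=k(e^{v_j}+e^{v_{j+1}}-2e^{v_{j+2}})$. Taylor expansion gives
\[
Z_j=\tfrac16S_j(\beta_{j+1}-\beta_{j+2})'+kS_jg_j(v)+O(kS_j|v|^3e^{2|v|}),
\]
where the $g_j$ are quadratic forms on $H$, related by cyclic permutations. The remainder is $o(1)$.

In the first term we write $\beta=b-v$. The part containing $b$ gives $\frac16\int\chi'dI_j$. The covariation of $S_j$ and $v_{j+1}-v_{j+2}$ vanishes, so the other part equals $\frac16\int(v_{j+1}-v_{j+2})\,d(\chi'S_j)=o(1)$.

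The eigenvalues of $1-\Lambda$ on $H$ have positive real part. Hence there is a quadratic form $f_j$ with $\nabla f_j\cdot(1-\Lambda)v=g_j$. By It\^o's formula,
\[
kg_j(v)\,dx=\gamma\,dx+\nabla f_j(v)\cdot db-df_j(v)+O(k|v|^3e^{|v|})\,dx,
\]
where $\gamma=\frac34\Delta f_j$ does not depend on $j$. We multiply by $\chi'S_j$ and integrate, using integration by parts for $df_j(v)$. All terms except the first are $o(1)$ by Proposition~\ref{burke}. This proves \eqref{claim}.
\end{proof}

The next proposition is the key step.

\begin{prop}\label{sym}
If $S$ is a Brownian solution, then $\cB_kS(t)$ and $\cA_kS(t)$ have modifications which are Brownian solutions.
\end{prop}
\begin{proof}
By translation invariance it suffices to treat $\cB_k$. Put
\[
\cP(t,x,q)=kV_{\p_xI(t,x)}(q)+k^2W_{S^*(t,x)}(q).
\]
The product of $\p_xI$ with a function of class $C^1$ in $x$ is defined by integration by parts. We shall prove that $\p_tp=\cP(t,x,p)$.

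\emph{Step 1: a finite starting point.}
Let $p^\delta(t,x,z,q)$ solve \eqref{ric} with $S^\delta(t)$ in place of $S$, starting from $q$ at $z$. In Case A it exists for all $x\geq z$ because $S^\delta$ has positive entries. Let $D^\delta(x,y)$ be the linearized flow from $y$ to $x$ along this solution. By Lemma~\ref{WZ} and \eqref{br}, the vector $\zeta=\p_tp^\delta-kV_{Y^\delta}(p^\delta)$ satisfies
\[
\zeta'=kDV_{S^\delta}(p^\delta)\zeta-k^2\nu^{-1}W_{S^\delta\times Y^\delta}(p^\delta),\qquad\zeta(z)=-kV_{Y^\delta(z)}(q).
\]
Therefore
\[
\begin{split}
\p_tp^\delta={}&kV_{Y^\delta(x)}(p^\delta)-kV_{Y^\delta(z)}(q)\cdot\nabla_qp^\delta\\
&-\frac{k^2}{\nu}\int_z^xD^\delta(x,y)W_{(S^\delta\times Y^\delta)(y)}(p^\delta(y))\,dy.
\end{split}
\]
Since $S^\delta\to S$ locally uniformly, $p^\delta$ and $D^\delta$ converge locally uniformly, together with their first derivatives in $x,y,z$. We test the identity and integrate the three terms by parts in $x$, $z$ and $y$ respectively. Lemma~\ref{WZ} then allows us to let $\delta\to0$.

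For a fixed vector $X$,
\[
\p_y\big(D(x,y)W_X(p(y))\big)=-kD(x,y)[V_{S(y)},W_X](p(y)).
\]
This vanishes for $X=S^*(y)$ by \eqref{br}. So the integral in $y$ leaves only its boundary terms. We obtain, for $p=p(t,x,z,q)$,
\begin{equation}\label{lax}
\p_tp=\cP(t,x,p)-\cP(t,z,q)\cdot\nabla_qp\quad\text{on }\{z<x\}.
\end{equation}
After testing in $(x,z,q)$, the right side is locally integrable in $t$.

\emph{Step 2: removal of the starting point.}
Fix $\chi\in C_0^\infty(\R)$ and a bounded time interval. Put $\theta_n(z)=\eta(z+n)$ for large $n$. We choose a probability density $\rho_n(t,z,q)$ in $(z,q)$ as follows.

In Case B, $dq$ is normalized area and $\rho_n=\theta_n(z)$. In Case A, $dq$ is Lebesgue measure in $\log q\in H$, and
\[
\rho_n=\theta_n(z)\,\vartheta\big(\log q-\Pi F_{\theta_n}(S(t))\big).
\]
Here $\vartheta\in C_0^\infty(H)$ is a probability density and $\Pi$ is the orthogonal projection onto $H$. By \eqref{FG}, $\rho_n$ is absolutely continuous in $t$.

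Let $p(t,x)$ be the limit given by Lemma~\ref{sync} for $S(t)$, and put
\[
d_n(t)=\iint_{\mathrm{supp}\,\rho_n(t)}\ \sup_{x\in\mathrm{supp}\,\chi}|p(t,x,z,q)-p(t,x)|\,dz\,dq.
\]
By that lemma, $d_n(t)\to0$ in probability for each $t$. Also $d_n$ is bounded, for almost every $t$, by a finite random constant independent of $n$. Hence $d_n\to0$ in probability in $L^2(dt)$.

We test \eqref{lax} with $\chi(x)\rho_n(t,z,q)$. The contribution of the starting point is
\[
\int\chi(x)\iint\big(\p_t\rho_n-\rho_n\cP(t,z,q)\cdot\nabla_q\big)\big(p(t,x,z,q)-p(t,x)\big)\,dz\,dq\,dx.
\]
We could subtract $p(t,x)$ here because $\iint\rho_n=1$. Now integrate by parts in $q$. In the term containing $\p_zI$, integrate by parts in $z$, use
\[
\p_zp=-kV_{S(z)}(q)\cdot\nabla_qp,
\]
and integrate by parts in $q$ once more. No derivative of $p$ is left, so the contribution is at most $C_n(t)d_n(t)$.

In Case B the factor $C_n(t)$ is controlled by $1+\sup|I(z)-I(-n)|$. In Case A it is controlled by a polynomial in $|G_{\theta_n}|$ and the suprema of $|S(z)/q|$, $|q/S(z)|$ and $|(I(z)-I(-n))/q|$. All suprema are over the support of $\rho_n$. These quantities have moments of all orders, and their laws do not depend on $n$ or $t$. Hence $\int C_nd_n\,dt\to0$ in probability.

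In the term $\cP(t,x,p)$ we integrate by parts in $x$ and use \eqref{ric}. Replacing $p(t,x,z,q)$ by $p(t,x)$ then costs at most $C(1+\sup_{\mathrm{supp}\,\chi}|I(t)|)d_n(t)$, with a random constant $C$ independent of $n$ and $t$. Letting $n\to\infty$, we get almost surely
\begin{equation}\label{pt}
\int\chi p(t_2)\,dx-\int\chi p(t_1)\,dx=\int_{t_1}^{t_2}\!\int\chi\big(kV_{dI}(p)+k^2W_{S^*}(p)\,dx\big)\,dt.
\end{equation}

\emph{Step 3: conclusion.}
We have $\int\chi\wt S\,dx=\int\chi S\,dx+k^{-1}\int\chi'p\,dx$. By \eqref{weak} and \eqref{pt}, its time derivative is
\[
-\int\chi'\big(R_p\,dI-kW_{S^*}(p)\,dx\big).
\]
By \eqref{newflux}, this is \eqref{weak} for $\wt S$. Proposition~\ref{burke} and Lemma~\ref{reg} finish the proof.
\end{proof}

\section{Multilinear estimates}
In this section we show that the solutions of \eqref{trunc} satisfy \eqref{cons} asymptotically. We write $P=P_\ep$. Then $u_{\ep,L}=Pw$, where
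\begin{equation}\label{weq}
(i\p_t+\p_x^2)w=\p_xP\big((\overline{Pw})^2\big),\qquad w(0)=u_0^L.
\end{equation}
All but finitely many Fourier modes of $w$ evolve linearly. The others solve an ODE which conserves the $L^2$ norm. This ODE is divergence free, because its nonlinear part is antiholomorphic. So $w$ is global, and $w(t)$ has the law of $u_0^L$ for every $t$.

Let $U_{\ep,L}$ be the primitive of $u_{\ep,L}$ which solves $(i\p_t+\p_x^2)U=P^2(\overline u^2)$ and vanishes at $(t,x)=(0,0)$. Fix $j$ and put $b+ia=2\omega^jU_{\ep,L}$. Then $\p_tb=-a''-P^2(a'b')$, and hence
\begin{equation}\label{defect}
\frac{d}{dt}\int\chi e^b\,dx=\int\chi'e^ba'\,dx+E,\qquad E:=\int a'b'(1-P^2)(\chi e^b)\,dx.
\end{equation}
The error $E$ is not small at a fixed time. We remove it by using its oscillation in $t$.

Put $\mathsf w(y)=\ep^{1/2}w(\ep y)$. By a \emph{local polynomial} we mean a real valued finite sum of fields
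\[
Q(x)=\int_{\R^n}f(x/\ep-y_1,\dots,x/\ep-y_n)\prod_{l=1}^n\mathsf w_l(y_l)\,dy,
\]
where $\mathsf w_l\in\{\mathsf w,\overline{\mathsf w}\}$ and the Schwartz kernels $f$ do not depend on $\ep$. Local polynomials form an algebra.

For $x$ in a fixed compact set and large $L$, replacing the periodic noise by white noise on $\R$ changes $Q(x)$ and $b(x)-b(0)$ by $O(\ep^{10})$ in every $\|\cdot\|_r$. We make this replacement in estimates at a fixed time. Then $Q$ has a finite Wiener chaos expansion with Schwartz kernels. If $\E Q=0$, we put
\[
\|Q\|_*^2=\ep^{-1}\int\E[Q(0)Q(x)]\,dx.
\]
This number does not depend on $\ep$.

\begin{lemm}\label{gauss}
Let $\chi\in C_0^\infty(\R)$, put $\psi=\chi e^{b-b(0)}$, and let $Q$ be a local polynomial.\\
{\rm (i)} If $\E Q=0$, then $\|\int\psi Q\,dx\|_2\to0$ as $\ep\to0$.\\
{\rm (ii)} If $Q$ belongs to the third chaos, then
\[
\limsup_{\ep\to0}\ \ep^{-1/2}\Big\|\int\psi Q\,dx\Big\|_2\leq C_\chi\|Q\|_*.
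\]
\end{lemm}
\begin{proof}
By the Cameron--Martin formula,
\[
\E[\psi(x)\psi(y)Q(x)Q(y)]=\E[\psi(x)\psi(y)]\ \E[Q^h(x)Q^h(y)].
\]
Here $Q^h$ is obtained by shifting $w$ by a deterministic function $h$, which is a constant multiple of $P(\mathbf 1_{[0,x]}+\mathbf 1_{[0,y]})$ with oriented intervals. The function $h$ is bounded, so the shift of $\mathsf w$ is $O(\ep^{1/2})$.

The shift of an element of the $n$th chaos has a component in the chaos of order $n-l$ for each $0\leq l\leq n$. Its kernel is rapidly decreasing and of size $O(\ep^{l/2})$. Put $\varpi=(1+|x-y|/\ep)^{-2}$. Then $\E[Q^h(x)Q^h(y)]=O(\ep+\varpi)$ in (i), while in (ii)
\[
\E[Q^h(x)Q^h(y)]=\E[Q(x)Q(y)]+O(\ep\varpi+\ep^3).
\]
The function $\E[\psi(x)\psi(y)]$ converges uniformly to a continuous function with compact support. Integration in $x$ and $y$ gives both claims.
\end{proof}

\begin{prop}\label{galerkin}
The estimate \eqref{holder} holds for $b$, uniformly in $\ep\leq1$ and $L\geq1$. For each $\chi,t_1,t_2$ we have $\int_{t_1}^{t_2}E\,dt\to0$ in probability as $\ep\to0$ and $L\to\infty$.
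\end{prop}
\begin{proof}
At a fixed time $a'$ is independent of $b'$. So if $f$ depends only on $b'$, then
\begin{equation}\label{indep}
\Big\|\int fa'\,dx\Big\|_r\lesssim\sum_{n}\big\|\,\|f\|_{L^2(n,n+1)}\big\|_r.
\end{equation}
Also $\|b'(x)\|_r\lesssim\ep^{-1/2}$, and $\|b(x)-b(y)\|_r\lesssim|x-y|^{1/2}$ for $|x-y|\leq1$.

Let $\chi$ be a bump of width $\lambda\leq1$, which we may center at $0$. The $L^2_x$ norm of $\psi-\psi(\cdot-y)$ has moments of size $O(|y|^{1/2}\lambda^{-1})$. The kernel of $P^2$ is a Schwartz function at scale $\ep$ with integral one. So \eqref{indep} gives
\[
\|e^{-b(0)}E\|_r\lesssim\lambda^{-1},\qquad\Big\|\frac d{dt}\log\int\chi e^b\,dx\Big\|_r\lesssim\lambda^{-3/2}.
\]
Now \eqref{holder} follows as in Lemma~\ref{reg}. In particular, $\sup_{[t_1,t_2]}e^{b(t,0)}$ is bounded in probability.

Next fix $\chi$. The difference $\psi(x)-\psi(y)-\psi(x)(b(x)-b(y))$ has moments of size $O(|x-y|)$. It vanishes unless $x$ or $y$ lies in the support of $\chi$. Hence \eqref{indep} gives
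\begin{equation}\label{Emain}
e^{-b(0)}E=\ep^{-1/2}\int\psi Q\,dx+O(\ep^{1/2}),\qquad Q:=\ep^{1/2}a'b'(1-P^2)b.
\end{equation}
The symbol $(1-\varphi(\xi)^2)\varphi(\xi)/\xi$ is smooth with compact support, so $Q$ is a local polynomial. Since $\varphi$ is even, $\E[b'(1-P^2)b]=0$. Thus $Q$ belongs to the third chaos.

Let $Q^{(\theta)}$ be obtained from $Q$ by replacing $\mathsf w$ with $e^{i\theta\p_y^2}\mathsf w$. For $T>0$ put
\[
Q_T=\frac1T\int_0^TQ^{(\theta)}\,d\theta,\qquad\Psi=\int_0^T\Big(1-\frac\theta T\Big)Q^{(\theta)}\,d\theta.
\]
Both are local polynomials in the third chaos. By \eqref{weq},
\[
\p_t\Psi=\ep^{-2}(Q_T-Q)+\ep^{-3/2}\Psi_1,
\]
where the local polynomial $\Psi_1$ comes from the nonlinearity. Since $\E\Psi$ is constant in time, $\E\Psi_1=0$. The local polynomial $\ep^{3/2}a''\Psi$ also has mean zero, since the first and third chaoses are orthogonal. Finally, $\|\ep^{3/2}P^2(a'b')\Psi\|_r\lesssim\ep^{1/2}$. Therefore \eqref{Emain} and Lemma~\ref{gauss} give
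\[
E+\frac d{dt}\Big(\ep^{3/2}\int\chi e^b\Psi\,dx\Big)=e^{b(t,0)}\mathcal E(t),\qquad
\limsup\|\mathcal E(t)\|_2\leq C_\chi\|Q_T\|_*,
\]
where the law of $\mathcal E(t)$ does not depend on $t$. After integration in time, the boundary terms tend to zero in probability.

It remains to show that $\|Q_T\|_*\to0$ as $T\to\infty$. Split $Q$ orthogonally according to the number $l$ of factors $\overline{\mathsf w}$. By Plancherel's theorem,
\[
\|Q_T\|_*^2=\sum_{l=0}^3\int_{\xi_1+\xi_2+\xi_3=0}|f_l(\xi)|^2\,\Big|\frac1T\int_0^Te^{i\theta\Omega_l(\xi)}d\theta\Big|^2,
\]
with Schwartz functions $f_l$ and $\Omega_l=\pm\xi_1^2\pm\xi_2^2\pm\xi_3^2$. No choice of signs vanishes identically on this plane. Dominated convergence completes the proof.
\end{proof}

\section{Proof of the well-posedness and the mixing}
We first prove uniqueness in both cases.

\begin{prop}\label{unique}
Let $S$ be a Brownian solution of \eqref{common}. Then, for $t>0$ and $x\in\R$,
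\[
S(t,x)=\lim_{k\to\infty}\big(\cA_k^{\lfloor t/\tau\rfloor}S(0)\big)(x)\quad\text{in probability}.
\]
Consequently, for each $t\in\R$, $S(t)$ is a measurable function of $S(0)$, and this function is the same for all Brownian solutions.
\end{prop}
\begin{proof}
Fix $\chi$. We can approximate $G_\chi$ in mean by bounded Lipschitz functions of finitely many increments of $b$ in Case A, or of finitely many values of $S$ in Case B. The law of these data is the same for all solutions and all times. So \eqref{holder} shows that
\[
\sup_{|t_1-t_2|\leq\tau}\E|G_\chi(\widehat S(t_1))-G_\chi(\widehat S(t_2))|\to0\quad\text{as }k\to\infty,
\]
uniformly over all Brownian solutions $\widehat S$. Together with \eqref{FG} and Proposition~\ref{consist}, this gives
\begin{equation}\label{step}
\E|F_\chi(\cA_k\widehat S(t_1))-F_\chi(\widehat S(t_1+\tau))|=o(\tau),
\end{equation}
uniformly in $\widehat S$ and $t_1$.

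By Proposition~\ref{sym}, each $S^{(i)}=\cA_k^iS$ is a Brownian solution. Put $n=\lfloor t/\tau\rfloor$ and $t_i=(n-i-1)\tau$. Then
\[
F_\chi(\cA_k^nS(0))-F_\chi(S(n\tau))=\sum_{i=0}^{n-1}\Big(F_\chi(\cA_kS^{(i)}(t_i))-F_\chi(S^{(i)}(t_i+\tau))\Big).
\]
By \eqref{step}, this has mean absolute value $n\,o(\tau)=o(1)$. Both $\cA_k^nS(0)$ and $S(n\tau)$ are Brownian, so we may let $\chi$ concentrate at $x$ with an error uniform in $k$. With \eqref{holder} this proves the formula.

Negative times follow from the symmetry $S_j(t)\mapsto S_{-j}(-t)$ in Case A, and $S(t)\mapsto-S(-t)$ in Case B.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thmA}]
By Proposition~\ref{galerkin} and Kolmogorov's criterion, the family $U_{\ep,L}$ is tight in $C(\R;C^\alpha_{\loc})$ for every $0<\alpha<1/2$. Let $(U_0,U)$ be a limit in law of $(U_0,U_{\ep,L})$ along a sequence $\ep\to0$, $L\to\infty$. Then $U(0)=U_0$, and $U(t,\cdot)-U(t,0)$ has the law of $U_0$ for each $t$.

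We pass to the limit in the time integral of \eqref{defect}. The term $E$ disappears by Proposition~\ref{galerkin}. In the flux term we replace $\int\chi'e^ba'\,dx$ by
\[
-\int a\,\p_x\big(\eta_\delta*(\chi'e^b)\big)\,dx,
\]
which is a continuous function of the path. By \eqref{indep}, the error divided by $e^{b(t,0)}$ is $O(\delta^{1/2})$ in $\|\cdot\|_2$. This holds uniformly in $\ep$ and $L$, and also for the limit. Letting $\delta\to0$, we obtain \eqref{cons}. Thus $U$ is a Brownian solution.

By Proposition~\ref{unique}, $U$ is a measurable function of $U_0$ which does not depend on the sequence. This proves (i). Joint convergence in law of $(U_0,U_{\ep,L})$ to such a pair implies convergence in probability. Since $\p_x$ maps $C^\alpha_{\loc}$ into $H^s_{\loc}$ for $s<\alpha-1$, we obtain (iii).

Time translates of Brownian solutions are Brownian solutions, and so are their sums with random constants. Uniqueness therefore gives the group law, and (ii) follows.
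\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thmB}]
The system \eqref{chain} is divergence free and conserves $\sum_nS_n\cdot S_{n+1}$. So it preserves the Gibbs measure. Under this measure $(S_n)$ is a stationary Markov chain with isotropic steps. The step $S_{n+1}-S_n$ has conditional mean $(-\ep+O(\ep^2))S_n$, conditional covariance $\ep(1-S_n\otimes S_n)+O(\ep^2)$, and moments of size $O(\ep^{1/2})$. By the diffusion approximation of Markov chains (\cite{SV}, Section 11.2), each time slice converges in law to $\mu$.

With $\chi_n=\chi(\ep n)$, summation by parts gives
\begin{equation}\label{dweak}
\frac d{dt}\,\ep\sum_n\chi_nS_n=-\sum_n\frac{\chi_{n+1}-\chi_n}{\ep}\,S_n\times S_{n+1}.
\end{equation}
The terms $S_n\times S_{n+1}$ are martingale differences. So the proof of \eqref{holder} applies when $|t-t'|\geq\ep^2$. For smaller time differences we use $\|\dot S_n\|_r\lesssim\ep^{-3/2}$. Hence the interpolated fields are tight in $C(\R^2;\R^3)$.

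Split the sum in \eqref{dweak} into blocks $n_i\leq n<n_{i+1}$ of spatial length about $\delta$. On each block,
\[
\sum_nS_n\times S_{n+1}-S_{n_i}\times S_{n_{i+1}}=\sum_n(S_n-S_{n_i})\times(S_{n+1}-S_n).
\]
This has conditional mean zero given the earlier blocks, and its $\|\cdot\|_2$ norm is $O(\delta)$. Thus the right side of \eqref{dweak} differs from $-\sum_i\chi'(\ep n_i)S_{n_i}\times S_{n_{i+1}}$ by $O(\delta^{1/2})$. The latter is a Riemann sum for $-\int\chi'\,dI$. Letting $\ep\to0$ and then $\delta\to0$, we see that every limit in law is a Brownian solution. Proposition~\ref{unique} gives both (i) and (ii).
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{mix}]
We use the counterpart for \eqref{SM} of the Galilean symmetry of the cubic equation. For $X\in\R^3$ let $\widehat X$ be the matrix of $X\times$. For $\kappa\neq0$ define
\[
\Gamma_\kappa S=O^{-1}S,\qquad O'=\kappa\widehat SO,\qquad O(0)=1.
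\]
Since $d(O^{-1}S)=O^{-1}dS$, the map $\Gamma_\kappa$ preserves $\mu$. Up to a rotation, it commutes with the translations $\Theta_yS=S(\cdot+y)$. We claim that, for rotation invariant $f$,
\begin{equation}\label{galilei}
f\circ\Phi_t\circ\Gamma_\kappa=f\circ\Gamma_\kappa\circ\Theta_{2\kappa t}\circ\Phi_t\quad\mu\text{-a.e.}
\end{equation}

Let $S$ be a Brownian solution. Define $O_\delta(t,x)\in SO(3)$ by $O_\delta(0,0)=1$ and
\[
\p_xO_\delta=\kappa\widehat{S^\delta}O_\delta,\qquad
\p_tO_\delta=(\kappa\widehat{Y^\delta}-\kappa^2\widehat S)O_\delta\ \text{ at }x=0.
\]
Since $\p_tS^\delta=\p_xY^\delta$, we have $\p_tO_\delta=(\kappa\widehat{Y^\delta}+\widehat{\Xi_\delta})O_\delta$ for all $x$, where
\[
\p_x(O_\delta^{-1}\Xi_\delta)=\kappa^2O_\delta^{-1}(S^\delta\times Y^\delta).
\]
Integration by parts and Lemma~\ref{WZ} show that $\Xi_\delta\to-\kappa^2S$ in probability in $L^1_{\loc}$. A direct computation gives
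\[
\p_t(O_\delta^{-1}S^\delta)=\p_x\big(O_\delta^{-1}Y^\delta+2\kappa^{-1}O_\delta^{-1}\Xi_\delta\big)-O_\delta^{-1}(\Xi_\delta\times S^\delta).
\]

The maps $O_\delta$ are uniformly Lipschitz in $x$. Also $|\p_t\int\chi O_\delta\,dx|$ is bounded by a multiple of $\sup|I(t)|+\|\Xi_\delta(t)\|_{L^1}$, both taken near the support of $\chi$. So the $O_\delta$ are tight in $C(\R^2;SO(3))$. Let $(S,O)$ be a limit in law of $(S,O_\delta)$, and put $\check S=O^{-1}S$. Then $\check S(t)$ is a rotation of $\Gamma_\kappa S(t)$, and
\[
\p_t\check S=\p_x(\check S\times\p_x\check S)-2\kappa\p_x\check S.
\]
After an independent uniformly distributed rotation, $\check S(t,x+2\kappa t)$ is therefore a Brownian solution. By uniqueness $\Phi_t$ commutes with rotations, and \eqref{galilei} follows.

Now assume $\int f\,d\mu=0$, and let $\langle\cdot,\cdot\rangle$ be the pairing in $L^2(\mu)$. As $\kappa\to0$ we have $\Gamma_\kappa S\to S$ locally uniformly. Since $\Gamma_\kappa$ preserves $\mu$, it follows that $f\circ\Gamma_\kappa\to f$ and $g\circ\Gamma_\kappa\to g$ in $L^2(\mu)$. By \eqref{galilei},
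\[
\langle f\circ\Phi_t,g\rangle=\langle f\circ\Phi_t\circ\Gamma_\kappa,g\circ\Gamma_\kappa\rangle
=\langle f\circ\Theta_{2\kappa t}\circ\Phi_t,g\rangle+o(1)
\]
as $\kappa\to0$, uniformly in $t$. Averaging over $0<\kappa<\kappa_0$ gives
\[
|\langle f\circ\Phi_t,g\rangle|\leq\Big\|\frac1{\kappa_0}\int_0^{\kappa_0}f\circ\Theta_{2\kappa t}\,d\kappa\Big\|_{L^2(\mu)}\|g\|_{L^2(\mu)}+o(1).
\]
Translations are ergodic for $\mu$, so the first term tends to zero as $|t|\to\infty$ by the mean ergodic theorem. Letting $\kappa_0\to0$ completes the proof.
\end{proof}

\end{document}
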